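\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\di}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\fa}{\mathbf a}
\newcommand{\fb}{\mathbf b}
\newcommand{\BB}{\mathcal B}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title[H\"older continuity in the full range]{H\"older continuity for generalized parabolic $p$-Laplacian equations in the full range of growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded weak solutions of equations with measurable coefficients modelled on
\[
u_t-\di\left(\frac{g(|Du|)}{|Du|}Du\right)=0,\qquad g=G',\qquad g_0G(s)\le sg(s)\le g_1G(s).
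\]
Hwang and Lieberman proved that they are H\"older continuous if $g_1\le2$ or $g_0\ge2$. We prove this for all $1<g_0\le g_1<\infty$. The estimate in the intrinsic metric requires only $g_0>1$, and its constants do not involve $g_1$. Examples show that these ranges are exact. The proof doubles the space variable and makes no distinction between degenerate and singular equations. It also applies to growth functions $G(x,t,s)$ that are merely measurable in $t$.
\end{abstract}

\maketitle

\section*{Introduction}

The theorems of De Giorgi \cite{DG} and Nash \cite{Nash} give the H\"older continuity of solutions of linear elliptic and parabolic equations with measurable coefficients. For the quasilinear equation
\begin{equation}\label{eq}
u_t-\di\A(x,t,u,Du)=0,
\end{equation}
with $\A\cdot\xi\ge C_0|\xi|^p$ and $|\A|\le C_1|\xi|^{p-1}$, the case $p=2$ is treated in \cite{LSU}. DiBenedetto \cite{DB86} settled the degenerate case $p>2$ by intrinsic scaling, and Chen and DiBenedetto \cite{CD88,CD92} settled the singular case $p<2$. Later proofs can be found in \cite{GSV,DGV,Liao}. The classical arguments depend on the sign of $p-2$. This sign decides whether the time scale $k^{2-p}\rho^p$, attached to a height $k$ and a radius $\rho$, grows or shrinks as $k$ decreases.

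Following the elliptic theory of Lieberman \cite{Lie91}, Hwang and Lieberman \cite{HL} replaced the power by a general function. Let $g$ be continuous and nondecreasing on $[0,\infty)$, with $g(0)=0$ and $g(s)>0$ for $s>0$, and let $G(s)=\int_0^sg$. They assumed that
\begin{equation}\label{HLstr}
\A\cdot\xi\ge C_0G(|\xi|),\qquad |\A|\le C_1g(|\xi|),
\end{equation}
and that, for all $s>0$ and some $1<g_0\le g_1<\infty$,
\begin{subequations}\label{indices}
\begin{align}
sg(s)&\ge g_0G(s),\label{lower}\\
sg(s)&\le g_1G(s).\label{upper}
\end{align}
\end{subequations}
Their main result \cite[Theorem 2.5]{HL}, published in \cite{HL1,HL2}, is a H\"older estimate for bounded solutions under the further hypothesis that $g_1\le2$ or $g_0\ge2$. This hypothesis makes the time scale $k^2/G(k/\rho)$ monotone in $k$. Without it, an equation can change from degenerate to singular and back on infinitely many scales. This happens for suitable choices of
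\[
g(s)=s\exp\int_1^s\frac{\epsilon(\sigma)}{\sigma}\,d\sigma,\qquad |\epsilon|\le\tfrac12 .
\]

To our knowledge, the restriction has not been removed for equations with measurable coefficients. The closest result is due to Skrypnik and Voitovych \cite{SV1,SV2}, who allow $g$ to depend on $(x,t)$. In \cite{SV2} they prove continuity at points $(x_0,t_0)$ where $g(x_0,t_0,s)/s$ is monotone for large $s$. In the mixed range $g_0<2<g_1$, H\"ast\"o and Ok \cite{HO} proved higher integrability of the gradient. Gradient regularity is known in that range for systems with Uhlenbeck structure \cite{OSS}, and, by recent work of Antonini \cite{An}, for equations in which $\A$ is differentiable and monotone in $\xi$ and H\"older continuous in $x$.

Here we remove the restriction and determine the exact range of the estimate. We write the structure conditions as
\begin{equation}\label{str}
\A\cdot\xi\ge C_0|\xi|g(|\xi|),\qquad |\A|\le C_1g(|\xi|).
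\end{equation}
Under \eqref{upper}, condition \eqref{HLstr} implies \eqref{str} with $C_0/g_1$ in place of $C_0$, so nothing is lost. Theorem~\ref{T:main} gives the H\"older continuity of bounded solutions for all $1<g_0\le g_1<\infty$. It also shows that the estimate of \cite{HL} in the intrinsic metric follows from \eqref{str} and \eqref{lower} alone, with constants depending only on $N$, $g_0$, $C_0$ and $C_1$. Thus $g(s)=e^s-1$ is allowed, and for $g(s)=s^{p-1}$ the constants are uniform in $p\in[g_0,\infty)$. Theorem~\ref{T:sharp} gives the converses. Condition \eqref{lower} is necessary for the intrinsic estimate. When $N\ge2$, condition \eqref{upper} is necessary for the estimate by a power of $|t_1-t_2|$. For $g(s)=\log(1+s)$, bounded solutions can be discontinuous.

The same proof works when $g=g(x,t,s)$ is a Borel function that is of the above kind for each $(x,t)$. In this \emph{nonautonomous case} we assume \eqref{indices} at every $(x,t)$ and, for some $L\ge1$,
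\begin{equation}\label{nonaut}
L^{-1}\le G(x,t,1)\le L,\qquad G(x,t,s)\le LG(y,t,s)\quad\text{if }1\le s\le|x-y|^{-1}.
\end{equation}
No continuity in $t$ is required. Theorem~\ref{T:nonaut} gives H\"older continuity in this case. It covers $G=s^{p(x,t)}$ with $g_0\le p(x,t)\le g_1$ and
\[
|p(x,t)-p(y,t)|\le L_0/\log(e+|x-y|^{-1}).
\]
It also covers $G=s^p+a(x,t)s^q$ with $1<p\le q\le p+\beta$, where $a\ge0$ is bounded and $a(x,t)\le L_0(a(y,t)+|x-y|^\beta)$. The first model was treated in \cite{AZ} for exponents that are log-H\"older continuous in $(x,t)$. The second was treated in \cite{KMS} for $p\ge2$ and $a\in C^{\beta,\beta/2}$; see also \cite{SS}. We do not consider the non-logarithmic conditions of \cite{SV2}.

Let $\Omega\subset\R^{N+1}$ be open. By a \emph{bounded weak solution} we mean a function $u\in L^\infty(\Omega)$ with spatial gradient $Du\in L^1_{\rm loc}(\Omega)$ such that $|Du|g(|Du|)\in L^1_{\rm loc}(\Omega)$, the flux $\A(x,t,u,Du)$ is measurable, and
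\[
\iint_\Omega\bigl(-u\varphi_t+\A(x,t,u,Du)\cdot D\varphi\bigr)\,dx\,dt=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
No continuity of $u$ is assumed.

Our method is to apply De Giorgi's technique to
\[
v(x,y,t)=u(x,t)-u(y,t).
\]
This function solves an equation of the same type in $2N$ space variables, and by antisymmetry it is nonpositive on half of the ball \emph{at every time}. Hence there is no alternative to consider, and no measure information has to be carried forward in time. At each dyadic height, a truncated energy of $v$ decreases as long as it is not small and is close to the energy at the previous height. We wait for the heights one after another, so it does not matter how their time scales are ordered.

Several ingredients come from earlier work. The additional space variable was introduced by Kruzhkov \cite{Kr67} for gradient estimates in one space dimension, and he also deduced continuity in $t$ from continuity in $x$ in \cite{Kr69}. The recursion in Proposition~\ref{P:shrink} is inspired by the one in \cite{CD92} (see \cite[Chapter IV]{DB93}), although we use no logarithmic estimate. We truncate by barriers instead of multiplying by cutoff functions, as in \cite{CCV}; this is what lets us dispense with \eqref{upper}. We mollify in space only, as in \cite{BGS}.

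Section~\ref{S1} fixes notation and reduces the structure conditions to one inequality. Section~\ref{S2} states two oscillation lemmas and derives the theorems from them. The lemmas are proved in Section~\ref{S3}, and the examples are constructed in Section~\ref{S4}. Section~\ref{S5} contains the energy estimate and the other auxiliary results.

\section{Preliminaries}\label{S1}

\subsection{Notation}
\begin{itemize}
\item[(1)] The data are $N$, $g_0$, $C_0$ and $C_1$, where $C_0\le C_1$. From now on,
\[
p=g_0,\qquad \kappa=8C_1/C_0,\qquad \fa=\A(x,t,u,Du).
\]
The functions $|\fa|$, $\fa\cdot Du$ and $|Du|^p$ are locally integrable. All oscillations are essential oscillations. The constant $\gamma$ may change from line to line.

\item[(2)] $B_\rho(x_0)$ is a ball in $\R^N$, and $B_\rho=B_\rho(0)$. Points of $\R^{2N}$ are written $z=(x,y)$. The ball of radius $r$ about the origin of $\R^{2N}$ is $\BB_r$, and $\BB=\BB_1$. We write $\m$ for Lebesgue measure on $\BB$ normalized by $\m(\BB)=1$, and $\fint$ for the integral with respect to $\m$. We set $\psi(z)=1-|z|$.

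\item[(3)] In the \emph{autonomous case}, by which we mean that $g=g(s)$ satisfies \eqref{lower}, we use the cylinders
\[
Q^{x_0,t_0}_{k,\rho}=B_\rho(x_0)\times(t_0-T_{k,\rho},t_0),\qquad T_{k,\rho}=\frac{k^2}{G(k/\rho)},\qquad Q_{k,\rho}=Q_{k,\rho}^{0,0}.
\]
\end{itemize}

\subsection{Geometry}
Let $U=\osc_\Omega u$, which we may assume to be positive. As in \cite{HL}, we measure time by
\[
|\tau|_G=\frac{U}{G^{-1}(U^2/|\tau|)},\qquad |0|_G=0.
\]
Then $|\tau|_G\le r$ if and only if $|\tau|\le T_{U,r}$. Since $G$ is convex and $G(0)=0$,
\begin{equation}\label{convex}
G(\theta s)\le\theta G(s)\quad(0\le\theta\le1),\qquad T_{k,r}\le\frac rR\,T_{k,R}\quad(0<r\le R).
\end{equation}

\subsection{Useful inequalities}
The monotonicity of $g$ gives
\begin{equation}\label{gG}
G(s)\le sg(s)\le G(2s).
\end{equation}
Integrating $g/G$, we see that \eqref{lower} and \eqref{upper} imply, respectively,
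\begin{equation}\label{powers}
G(\beta s)\ge\beta^pG(s),\qquad G(\beta s)\le\beta^{g_1}G(s)\qquad(\beta\ge1).
\end{equation}

The structure conditions will be used only through the inequality
\begin{equation}\label{D}
\fa\cdot Du\ \ge\ 2\lambda|\fa|+\mu(t)\left(\frac{|Du|^p}{\lambda^p}-\Lambda\right).
\end{equation}
Here $\lambda>0$ and $\Lambda\ge1$ are constants, and $\mu$ is a positive, bounded, measurable function of $t$ alone.

\begin{lemma}\label{L:structure}
Assume \eqref{str}.
\begin{enumerate}
\item[(a)] In the autonomous case, \eqref{D} holds in $\Omega$ for every $\lambda>0$, with $\Lambda=2\kappa^p$ and $\mu=cG(\kappa\lambda)$, where $c=C_0/(2\kappa^p)$.
\item[(b)] In the nonautonomous case, let $M\ge1$. There are $\Lambda\ge1$ and $c>0$, depending only on the data, $g_1$, $L$ and $M$, with the following property. If $B_r(x_0)\times I\subset\Omega$, $r\le1$ and $1\le\lambda\le M/r$, then \eqref{D} holds in $B_r(x_0)\times I$ with a function $\mu$ satisfying $c\lambda\le\mu\le c^{-1}\lambda^{g_1}$.
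\end{enumerate}
Both statements are pointwise, so the exceptional null set does not depend on $\lambda$ or on the cylinder.
\end{lemma}

\begin{proof}
Fix a point, and write $s=|Du|$ and $m=\kappa\lambda$. By \eqref{str},
\[
\fa\cdot Du-2\lambda|\fa|\ge g(s)(C_0s-2C_1\lambda)=\frac{C_0}2\Bigl[sg(s)+g(s)\Bigl(s-\frac m2\Bigr)\Bigr].
\]
By \eqref{gG} and \eqref{powers},
\[
g(s)\Bigl(s-\frac m2\Bigr)\ge-\frac m2\,g\Bigl(\frac m2\Bigr)\ge-G(m),\qquad
sg(s)\ge G(s)\ge G(m)\Bigl(\frac{s^p}{m^p}-1\Bigr).
\]
Therefore
\begin{equation}\label{pointwise}
\fa\cdot Du-2\lambda|\fa|\ge\frac{C_0}{2\kappa^p}\,G(\kappa\lambda)\left(\frac{|Du|^p}{\lambda^p}-2\kappa^p\right),
\end{equation}
which is (a).

In the nonautonomous case, \eqref{pointwise} holds with $G(x,t,\kappa\lambda)$. Put $\sigma=\max\{1,\lambda/M\}$ and $\Theta(t)=G(x_0,t,\sigma)$. Then $1\le\sigma\le1/r$ and $\sigma\le\lambda\le M\sigma$. By \eqref{nonaut} and \eqref{powers},
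\[
L^{-1}\Theta(t)\le G(x,t,\kappa\lambda)\le L(\kappa M)^{g_1}\Theta(t)\qquad\text{for }x\in B_r(x_0).
\]
Hence \eqref{D} holds with $\mu=C_0\Theta/(2L\kappa^p)$ and $\Lambda=2\kappa^pL^2(\kappa M)^{g_1}$. Finally, $\lambda/(ML)\le\sigma/L\le\Theta\le L\lambda^{g_1}$.
\end{proof}

\section{The oscillation lemmas and the proof of H\"older continuity}\label{S2}

In the first three lemmas, $u$ is a bounded weak solution of \eqref{eq} under \eqref{str}, in either the autonomous or the nonautonomous case. The constant $\Lambda$ in \eqref{D} is fixed. We take $\omega>0$ and $I=(t_0,t_1)$, and we assume that
\begin{equation}\label{slice}
B_{2R}\times I\subset\Omega,\qquad \osc_{B_{2R}}u(\cdot,t)\le\omega\quad\text{for a.e. }t\in I.
\end{equation}
The first lemma says that the oscillation on time slices decreases after a waiting time.

\begin{lemma}[Main Lemma]\label{L:main}
There is $\eta\in(0,\frac18]$, depending only on $N$, $p$ and $\Lambda$, with the following property. Assume \eqref{slice}, and let $\mu_0>0$. Suppose that, for each $\lambda\in[\eta\omega/R,\omega/R]$, inequality \eqref{D} holds in $B_R\times I$ with some $\mu\ge\mu_0$. Then
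\[
\osc_{B_{R/8}}u(\cdot,t)\le(1-\eta)\omega\qquad\text{for a.e. }t\in\Bigl(t_0+\frac{3^p\omega^2}{\mu_0},\,t_1\Bigr).
\]
\end{lemma}

The second lemma passes from time slices to cylinders.

\begin{lemma}\label{L:time}
Assume \eqref{slice}, and suppose that \eqref{D} holds in $B_R\times I$ with $\lambda=3\omega/R$. Then
\[
\osc_{B_{2R}\times I}u\le\gamma\left(\omega+\frac1\omega\int_I\mu\,dt\right),
\]
where $\gamma$ depends only on $N$ and $\Lambda$.
\end{lemma}

Both are proved in Section~\ref{S3}. With $\eta$ from the Main Lemma, we set
\[
\alpha_0=\log_{16}\frac1{1-\eta}\in(0,1),\qquad\gamma_0=\frac{2\cdot3^p}{\eta}.
\]

\begin{lemma}\label{L:decay}
Assume \eqref{slice}, and let $\beta>0$. Suppose that \eqref{D} holds in $B_r\times I$ with some $\mu\ge\beta\lambda$ whenever $0<r\le R$ and $\eta\omega/R\le\lambda\le\omega/r$. Then, for a.e. $t\in(t_0+\gamma_0\omega R/\beta,t_1)$,
\[
\osc_{B_{2\rho}}u(\cdot,t)\le2\omega(\rho/R)^{\alpha_0}\qquad\text{for all }\rho\in(0,R].
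\]
\end{lemma}

\begin{proof}
Let $R_i=16^{-i}R$ and $\omega_i=(1-\eta)^i\omega$. Since $\omega_i/R_i$ increases with $i$, the interval $[\eta\omega_i/R_i,\omega_i/R_i]$ lies in $[\eta\omega/R,\omega/R_i]$. So we may apply the Main Lemma successively, with $R_i$, $\omega_i$ and $\mu_0=\beta\eta\omega_i/R_i$. The $i$th application lowers the bound $\omega_i$ on $B_{2R_i}$ to $\omega_{i+1}$ on $B_{R_i/8}=B_{2R_{i+1}}$, after a time $3^p\omega_iR_i/(\beta\eta)$. These times add up to at most $\gamma_0\omega R/\beta$. If $R_{i+1}<\rho\le R_i$, then $\omega_i\le2\omega_{i+1}\le2\omega(\rho/R)^{\alpha_0}$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{T:main}
Let $g=g(s)$ satisfy \eqref{lower} with $g_0>1$. Let $u$ be a bounded weak solution of \eqref{eq} in $\Omega$ under \eqref{str}, and let $U=\osc_\Omega u>0$. Then $u$ has a continuous representative. There are $\gamma\ge1$ and $\alpha\in(0,1)$, depending only on $N$, $g_0$, $C_0$ and $C_1$, such that
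\begin{equation}\label{E1}
|u(x_1,t_1)-u(x_2,t_2)|\le\gamma U\left(\frac{|x_1-x_2|+|t_1-t_2|_G}{R}\right)^\alpha
\end{equation}
whenever $(x_i,t_i)\in\Omega$ and $Q^{x_i,t_i}_{U,R}\subset\Omega$ for $i=1,2$. If \eqref{upper} also holds, with any finite $g_1$, then for the same points and with the same constants
\begin{equation}\label{E2}
|u(x_1,t_1)-u(x_2,t_2)|\le\gamma U\left(\frac{|x_1-x_2|}R+\Bigl(\frac{|t_1-t_2|}{T_{U,R}}\Bigr)^{1/g_1}\right)^\alpha.
\end{equation}
In particular, bounded weak solutions are locally H\"older continuous under \eqref{HLstr} and \eqref{indices}, for all $1<g_0\le g_1<\infty$.
\end{theorem}

Taking for $R$ half of the parabolic distance to the boundary used in \cite{HL}, one recovers from \eqref{E1} the form of the estimate given there.

\begin{proof}
Let $\Lambda$ and $c$ be as in Lemma~\ref{L:structure}(a). Suppose that $Q_{U,R}\subset\Omega$, and write $T=T_{U,R}$. We first show that
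\begin{equation}\label{decay}
\osc_{Q_{U,r}}u\le\gamma U(r/R)^{\alpha_0/2}\qquad\text{for }0<r\le R.
\end{equation}

Set $\delta=\min\{\eta,c/(2\gamma_0)\}$ and $R_0=\delta R$. If $\lambda\ge\eta U/R_0$, then $\lambda\ge U/R$, and \eqref{convex} gives
\[
\mu=cG(\kappa\lambda)\ge c\,\frac{\lambda R}U\,G\Bigl(\frac UR\Bigr)=\beta\lambda,\qquad\text{where }\beta=\frac{cUR}T.
\]
We apply Lemma~\ref{L:decay} in $B_{2R_0}\times(-T,0)$ with $\omega=U$. The waiting time is $\gamma_0\delta T/c\le T/2$. Thus, for $\rho\le R_0$ and a.e. $t\in(-T/2,0)$,
\[
\osc_{B_{2\rho}}u(\cdot,t)\le k:=\min\{U,\,2U(\rho/R_0)^{\alpha_0}\}.
\]

It suffices to prove \eqref{decay} when $r/R\le\min\{\delta^2,(3\kappa)^{-2}\}$. Take $\rho=\sqrt{rR}$, so that $r\le\rho\le R_0$. By \eqref{convex}, the interval $(-T_{U,r},0)$ lies in $(-T/2,0)$. We apply Lemma~\ref{L:time} on this interval, with $\rho$ and $k$ in place of $R$ and $\omega$. The number $\theta=3\kappa kr/(\rho U)$ is at most $1$, so
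\[
\mu=cG\Bigl(\frac{3\kappa k}\rho\Bigr)=cG\Bigl(\theta\,\frac Ur\Bigr)\le\frac{c\,\theta U^2}{T_{U,r}}.
\]
Hence
\[
\osc_{Q_{U,r}}u\le\gamma\Bigl(k+\frac{c\,\theta U^2}k\Bigr)=\gamma\Bigl(k+3c\kappa U\,\frac r\rho\Bigr).
\]
Since $\rho/R=r/\rho=(r/R)^{1/2}$, this proves \eqref{decay}. We put $\alpha=\alpha_0/2$.

Estimate \eqref{decay} holds equally for translated cylinders. Each point of $\Omega$ is interior to cylinders $Q^{x,t}_{U,r}$ with $r$ arbitrarily small and with $Q^{x,t}_{U,R}\subset\Omega$ for a fixed $R$. So the oscillation of $u$ on small neighborhoods of each point tends to zero, and $u$ has a continuous representative.

To prove \eqref{E1}, assume that $t_2\le t_1$ and put $r=|x_1-x_2|+|t_1-t_2|_G$. If $r\ge R$, there is nothing to prove. If $0<r<R$, both points lie in the closure of $Q^{x_1,t_1}_{U,r}$, and \eqref{decay} applies.

Inequality \eqref{E2} is trivial if $|t_1-t_2|\ge T$, and it reduces to \eqref{E1} if $t_1=t_2$. Otherwise $r=|t_1-t_2|_G$ lies in $(0,R)$, and \eqref{powers} gives $|t_1-t_2|=T_{U,r}\ge(r/R)^{g_1}T$. So \eqref{E2} follows from \eqref{E1}.
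\end{proof}

Letting $R\to\infty$ in \eqref{E1} gives a Liouville theorem.

\begin{corollary}
Under \eqref{str} and \eqref{lower}, with $g=g(s)$, every bounded weak solution in $\R^N\times(-\infty,0)$ is constant.
\end{corollary}

The nonautonomous case follows from the same lemmas.

\begin{theorem}\label{T:nonaut}
Let $g=g(x,t,s)$ satisfy \eqref{indices} and \eqref{nonaut}, with $1<g_0\le g_1<\infty$. Let $u$ be a bounded weak solution of \eqref{eq} in $\Omega$ under \eqref{str}. Then $u$ is locally H\"older continuous. More precisely, if $R\le1$ and $B_R(x_0)\times(t_0-R,t_0)\subset\Omega$, then
\[
\osc_{B_r(x_0)\times(t_0-r^{g_1+1},\,t_0)}u\le\gamma(r/R)^\alpha\qquad\text{for }0<r\le R,
\]
where $\gamma$ and $\alpha\in(0,1)$ depend only on the data, $g_1$, $L$ and $U=\osc_\Omega u$.
\end{theorem}

\begin{proof}
Let $(x_0,t_0)=(0,0)$ and $\omega=\max\{1,U\}$. Take $\Lambda$ and $c$ from Lemma~\ref{L:structure}(b) with $M=3\omega$. Put $R_0=\delta R$, where $\delta=\min\{\eta,c/(2\gamma_0\omega)\}$. Then $\eta\omega/R_0\ge1$, so Lemma~\ref{L:decay} applies in $B_{2R_0}\times(-R,0)$ with $\beta=c$. Its waiting time is at most $R/2$. Thus, for $r\le R_0$ and a.e. $t\in(-R/2,0)$,
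\[
\osc_{B_{2r}}u(\cdot,t)\le k:=\min\{\omega,\,2\omega(r/R_0)^{\alpha_0}\}.
\]
Since $r\le k\le\omega$, the number $\lambda=3k/r$ lies in $[1,M/r]$. Lemma~\ref{L:time}, applied on the interval $(-r^{g_1+1},0)\subset(-R/2,0)$, bounds the oscillation in the statement by
\[
\gamma\Bigl(k+\frac{r^{g_1+1}}{ck}\Bigl(\frac{3k}r\Bigr)^{g_1}\Bigr)\le\gamma\bigl(k+\omega^{g_1-1}r\bigr)\le\gamma k.
\]
This proves the estimate with $\alpha=\alpha_0$ for $r\le R_0$. For $r>R_0$ it is trivial. H\"older continuity follows as in the previous proof.
\end{proof}

The last theorem shows that the hypotheses of Theorem~\ref{T:main} cannot be weakened.

\begin{theorem}\label{T:sharp}
Let $g=g(s)$, and consider equations \eqref{eq} satisfying \eqref{str} with $C_0=1/16$ and $C_1=15$.
\begin{enumerate}
\item[(a)] Suppose that $\inf_{s>0}sg(s)/G(s)=1$. For every $\varepsilon\in(0,\frac12)$, some such equation has a bounded weak solution in $B_1\times\R$ with
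\[
|u(\varepsilon e_1,0)-u(0,0)|\ge U/3.
\]
\item[(b)] Suppose that $\sup_{s>0}sg(s)/G(s)=\infty$ and $N\ge2$. For every $\varepsilon>0$, some such equation has a bounded weak solution in $B_1\times\R$ with
\[
|u(0,\tau)-u(0,0)|\ge U/4\qquad\text{for some }\tau\in(0,\varepsilon T_{U,1}].
\]
\item[(c)] Suppose that $g(s)=\log(1+s)$ and $N\ge2$. Then some such equation has a bounded weak solution with no continuous representative.
\end{enumerate}
The solutions in \textup{(a)} and \textup{(b)} are Lipschitz continuous and nonconstant.
\end{theorem}

Consequently, for a given $g$, estimate \eqref{E1} holds for all $C_0$ and $C_1$ if and only if \eqref{lower} holds for some $g_0>1$. For $N\ge2$, an estimate of the form \eqref{E2} holds for all $C_0$ and $C_1$ if and only if \eqref{indices} holds for some $1<g_0\le g_1<\infty$. Part (b) concerns the uniform estimate. We do not decide whether a single solution can fail to be H\"older continuous in $t$ when only \eqref{lower} holds.

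\section{Proof of the oscillation lemmas}\label{S3}

Throughout this section we assume \eqref{slice}. For $z=(x,y)\in\BB$ and $t\in I$, define
\[
v(z,t)=u(Rx,t)-u(Ry,t),
\]
so that $|v|\le\omega$. The reflection $(x,y)\mapsto(y,x)$ preserves each ball $\BB_r$ and changes the sign of $v$. Hence, for a.e. $t\in I$,
\begin{equation}\label{half}
|\BB_r\cap\{v(\cdot,t)\le0\}|\ge\tfrac12|\BB_r|\qquad\text{for all }r\in(0,1].
\end{equation}
For $k>0$ and $h\ge0$ we use the truncations
\begin{equation}\label{w}
w_{k,h}=\Bigl(\psi-h-\frac{\omega-v}k\Bigr)_+.
\end{equation}
They satisfy $0\le w_{k,h}\le\psi$, and so $w_{k,h}(\cdot,t)\in W_0^{1,p}(\BB)$ for a.e. $t$.

Put $\Gamma=3^p\Lambda$ and $\tau(k)=3^pk^2/\mu_0$. Suppose that \eqref{D} holds in $B_R\times I$ with $\lambda=k/R$ and $\mu\ge\mu_0$, and let $w=w_{k,h}$. By the energy estimate (Proposition~\ref{P:energy}), the function $E(t)=\fint w^2$ has a locally absolutely continuous representative, which we always use. The same estimate shows that, for a.e. $t$ and every $\delta>0$,
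\begin{equation}\label{drop}
\fint|Dw|^p\ge\Gamma\,\m(\{w>0\})+\delta\quad\Longrightarrow\quad E'(t)\le-\frac\delta{\tau(k)}.
\end{equation}

\subsection{The two basic propositions}
The first proposition makes the truncated energy small at all sufficiently late times.

\begin{proposition}\label{P:shrink}
For every $\nu\in(0,1)$ there is an integer $J\ge1$, depending only on $\nu$, $N$, $p$ and $\Lambda$, with the following property. Let $k_j=2^{-j}\omega$. Suppose that, for $j=1,\dots,J$, inequality \eqref{D} holds in $B_R\times I$ with $\lambda=k_j/R$ and some $\mu\ge\mu_0$. Then
\[
\fint w_{k_J,0}^2\le\nu\qquad\text{for a.e. }t\in\Bigl(t_0+\sum_{j=1}^J\tau(k_j),\,t_1\Bigr).
\]
\end{proposition}

\begin{proof}
Write $w_j=w_{k_j,0}$ and $E_j=\fint w_j^2\le1$. Where $w_j>0$, we have $w_{j-1}=(\psi+w_j)/2$, and therefore $w_{j-1}^2\ge\psi w_j$. It follows that
\begin{equation}\label{gap}
\fint w_j(\psi-w_j)\le E_{j-1}-E_j.
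\end{equation}
Also, $w_j=0$ where $v\le0$. By \eqref{half}, Lemma~\ref{L:poincare} applies to $w_j(\cdot,t)$. We use it with $\sigma=\sqrt{\nu/2}$, and we choose $\varepsilon\in(0,1)$ so that
\[
\gamma_1\sigma^{-3}\varepsilon^{1-1/p}\bigl(1+(\Gamma+1)^{1/p}\bigr)\le\nu/2,
\]
where $\gamma_1$ is the constant in that lemma. Together with \eqref{gap}, the lemma shows that
\begin{equation}\label{steep}
E_j>\nu\quad\text{and}\quad E_{j-1}-E_j\le\varepsilon\qquad\Longrightarrow\qquad\fint|Dw_j|^p>\Gamma+1.
\end{equation}

Now set
\[
J=\lceil1/\varepsilon\rceil,\qquad Y_j=\max\{\nu,1-j\varepsilon\},\qquad s_0=t_0,\qquad s_j=s_{j-1}+\tau(k_j).
\]
We claim that $E_j\le Y_j$ a.e. on $(s_j,t_1)$ for $j=0,\dots,J$. This is clear for $j=0$. Assume it for $j-1$. At almost every $t\in(s_{j-1},t_1)$ with $E_j(t)>Y_j$, we have $E_j>\nu$ and
\[
E_{j-1}-E_j\le Y_{j-1}-Y_j\le\varepsilon.
\]
By \eqref{steep} and \eqref{drop}, $E_j'(t)\le-1/\tau(k_j)$ at such times. Since $E_j\le1$, Lemma~\ref{L:ode} gives $E_j\le Y_j$ on $(s_j,t_1)$. This proves the claim, and $Y_J=\nu$.
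\end{proof}

The second proposition is De Giorgi's iteration, carried out on time slices.

\begin{proposition}\label{P:DG}
There is $\nu_0\in(0,1)$, depending only on $N$, $p$ and $\Lambda$, with the following property. Suppose that \eqref{D} holds in $B_R\times I$ with $\lambda=k/R$ and $\mu\ge\mu_0$. If $s\ge t_0$ and
\[
\fint w_{k,0}^2\le\nu_0\qquad\text{for a.e. }t\in(s,t_1),
\]
then $w_{k,1/2}(\cdot,t)=0$ for a.e. $t\in(s+\tau(k),t_1)$.
\end{proposition}

\begin{proof}
Let $n=2N$ and $b=4^{n+1}$. With $\gamma_2$ from \eqref{sobolev}, choose $\nu_0$ so that
\begin{equation}\label{nu0}
b\gamma_2(4b\nu_0)^{1/n}\le\frac1{4(\Gamma+2)}.
\end{equation}
For $i\ge0$, set
\[
h_i=\tfrac12-2^{-i-1},\quad f_i=w_{k,h_i},\quad Z_i=\fint f_i^2,\quad m_i=\m(\{f_i>0\}),\quad y_i=\nu_0b^{-i}.
\]
Let $s_0=s$ and $s_i=s_{i-1}+4^{-i-1}\tau(k)$. We claim that $Z_i\le y_i$ on $(s_i,t_1)$.

For $i=0$ this is the hypothesis. Assume it for $i-1$, and consider $t\in(s_{i-1},t_1)$. Since $f_{i-1}>2^{-i-1}$ wherever $f_i>0$,
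\[
m_i\le4^{i+1}y_{i-1}=4b\nu_0\,4^{-ni}.
\]
Suppose that $Z_i(t)>y_i$. Using $f_i\le1$ and \eqref{sobolev}, we find
\[
\frac{y_{i-1}}b<\fint f_i\le\gamma_2(4b\nu_0)^{1/n}4^{-i}\fint|Df_i|.
\]
By \eqref{nu0}, this gives $\fint|Df_i|\ge(\Gamma+2)4^{i+1}y_{i-1}$. Since $|Df_i|^p\ge|Df_i|-1$ on $\{f_i>0\}$ and $Df_i=0$ a.e. elsewhere,
\[
\fint|Df_i|^p\ge\fint|Df_i|-m_i\ge\Gamma m_i+4^{i+1}y_{i-1}.
\]
By \eqref{drop}, we have $Z_i'\le-4^{i+1}y_{i-1}/\tau(k)$ at almost every such time. Moreover, $Z_i\le Z_{i-1}\le y_{i-1}$ on $(s_{i-1},t_1)$. Lemma~\ref{L:ode}, with $\delta=y_{i-1}$, now proves the claim for $i$.

Finally, $s_i<s+\tau(k)$ and $w_{k,1/2}\le f_i$ for every $i$, while $y_i\to0$.
\end{proof}

\subsection{Proof of the Main Lemma}
Take $\nu_0$ from Proposition~\ref{P:DG}, and take $J$ from Proposition~\ref{P:shrink} with $\nu=\nu_0$. Put $\eta=2^{-J-2}$. The numbers $k_j/R$, for $1\le j\le J$, lie in $[\eta\omega/R,\omega/R]$, and
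\[
\sum_{j=1}^J\tau(k_j)+\tau(k_J)\le\Bigl(\frac13+\frac14\Bigr)\frac{3^p\omega^2}{\mu_0}\le\frac{3^p\omega^2}{\mu_0}.
\]
The two propositions therefore give $w_{k_J,1/2}(\cdot,t)=0$ for a.e. $t\in(t_0+3^p\omega^2/\mu_0,t_1)$. On $\BB_{1/4}$ this means that
\[
\omega-v\ge k_J\bigl(\psi-\tfrac12\bigr)\ge\frac{k_J}4=\eta\omega.
\]
Since $B_{1/8}\times B_{1/8}\subset\BB_{1/4}$, we conclude that $u(x,t)-u(y,t)\le(1-\eta)\omega$ for a.e. $x,y\in B_{R/8}$. \qed

\subsection{Proof of Lemma~\ref{L:time}}
Let $w=w_{3\omega,0}$. Since $\omega-v\le2\omega$, we have $w\ge\psi-\frac23>0$ on $\BB_{1/3}$, which contains $B_{1/5}\times B_{1/5}$. We integrate \eqref{energy} in time and use $0\le E\le1$. This gives
\[
\frac{\omega}{R^{N+1}}\int_I\int_{B_{R/5}}|\fa|\,dx\,dt\le\gamma\Bigl(\omega^2+\int_I\mu\,dt\Bigr).
\]
Choose $\zeta\in C_c^\infty(B_{R/5})$ with $\zeta\ge0$, $\int\zeta=1$ and $|D\zeta|\le\gamma R^{-N-1}$. Set $\bar u(t)=\int u(x,t)\zeta(x)\,dx$. The equation gives $\bar u'=-\int\fa\cdot D\zeta\,dx$, and so
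\[
\osc_I\bar u\le\gamma\Bigl(\omega+\frac1\omega\int_I\mu\,dt\Bigr).
\]
By \eqref{slice}, $|u(x,t)-\bar u(t)|\le\omega$ a.e. in $B_{2R}\times I$. The lemma follows. \qed

\section{Proof of the sharpness theorem}\label{S4}

In each case we construct a bounded function $u$ and a vector field $\fa$ such that $u_t=\di\fa$ and, almost everywhere,
\begin{equation}\label{pair}
Du\ne0,\qquad\fa\cdot Du\ge\tfrac1{16}|Du|g(|Du|),\qquad|\fa|\le5g(|Du|).
\end{equation}
This is enough. Put $e=Du/|Du|$ and $q=\fa/g(|Du|)$, and define
\[
\A(x,t,\xi)=\frac{g(|\xi|)}{|\xi|}\bigl[(q\cdot e)\xi+(e\cdot\xi)q-(q\cdot\xi)e\bigr],\qquad\A(x,t,0)=0.
\]
On the exceptional null set, take $q=e=e_1$. Then $\A(x,t,Du)=\fa$ a.e., and $\A\cdot\xi=(q\cdot e)|\xi|g(|\xi|)$. So \eqref{str} holds with $C_0=1/16$ and $C_1=15$.

\subsection{Proof of (a)}
There is $s>0$ with $g(s/\varepsilon)\le2g(s)$. Otherwise $g(\varepsilon\sigma)<g(\sigma)/2$ for all $\sigma>0$. Splitting the integral for $G(\sigma)$ at $\varepsilon\sigma$ would then give $G(\sigma)\le(1-\varepsilon/2)\sigma g(\sigma)$, contrary to the hypothesis.

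Let $u=f(x_1)$, where $f'=s/\varepsilon$ on $(0,\varepsilon)$ and $f'=s$ elsewhere, and let $\fa=g(s)e_1$. Then \eqref{pair} holds, $U\le3s$, and $f(\varepsilon)-f(0)=s$. \qed

\subsection{Proof of (b)}
By \eqref{gG}, the ratio $G(2s)/G(s)$ is unbounded. Choose $\beta>0$ with $16G(4\beta)\le\varepsilon G(8\beta)$, and put $\tau=2\beta/g(8\beta)$. Let $f$ be a Lipschitz sawtooth function with $0\le f\le\beta$ and $|f'|=\sqrt{63}\,\beta$ a.e. Let $h(t)=\beta\min\{1,t_+/\tau\}$, and set
\[
u=h(t)+\beta x_1+f(x_2),\qquad\fa=\bigl(g(8\beta)+h'(t)x_1\bigr)e_1.
\]
Then $u_t=\di\fa$ and $|Du|=8\beta$. Since $0\le h'\le g(8\beta)/2$, condition \eqref{pair} holds in $B_1\times\R$. We have $\beta\le U\le4\beta$ and $u(0,\tau)-u(0,0)=\beta$. Finally, by \eqref{gG},
\[
\frac\tau{T_{U,1}}\le\frac{2\beta}{g(8\beta)}\cdot\frac{G(4\beta)}{\beta^2}\le\frac{16G(4\beta)}{G(8\beta)}\le\varepsilon.
\]
This proves (b). \qed

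\subsection{Proof of (c)}
Let $\Omega=B_{e^{-4}}\times\R$. Write $r=(x_1^2+x_2^2)^{1/2}$ and $\ell=\log(1/r)\ge4$. Define
\[
u=u_1+u_2,\qquad u_1=\frac{x_1}{\max\{|x_1|,|x_2|\}},\qquad u_2=\frac{x_1}{\sqrt r},
\]
and
\[
\fa=\partial_2(x_2\ell)\,e_1-\partial_1(x_2\ell)\,e_2=\ell e_1+\frac{-x_2^2e_1+x_1x_2e_2}{r^2}.
\]
The field $\fa$ is divergence free in the sense of distributions, and $|\fa-\ell e_1|\le1$.

We have $Du_1=0$ where $|x_1|>|x_2|$. Where $|x_1|<|x_2|$, we have $\partial_1u_1=1/|x_2|$ and $|Du_1|\le\sqrt2/|x_2|\le2/r$. Moreover, $\partial_1u_2\ge\frac12r^{-1/2}$ and $|Du_2|\le r^{-1/2}$. Consequently,
\[
\partial_1u\ge\tfrac12|Du|,\qquad\tfrac12r^{-1/2}\le|Du|\le3/r,\qquad\ell/4\le g(|Du|)\le2\ell.
\]
As a function of $(x_1,x_2)$, $u$ is bounded and locally Lipschitz away from the origin. So $Du$ is its weak gradient, and $|Du|g(|Du|)\le6\ell/r$ is locally integrable. Furthermore,
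\[
\fa\cdot Du\ge\Bigl(\frac\ell2-1\Bigr)|Du|\ge\frac18|Du|g(|Du|),\qquad|\fa|\le\ell+1\le5g(|Du|).
\]
Thus \eqref{pair} holds. But $u\to\pm1$ as $r\to0$ within the sets $\{\pm x_1>|x_2|\}$, so $u$ has no continuous representative. \qed

\section{Proofs of the auxiliary results}\label{S5}

\subsection{The local energy estimate}

\begin{proposition}\label{P:energy}
Let $u$ be a bounded weak solution of \eqref{eq} under \eqref{str}, in the autonomous or the nonautonomous case, and assume \eqref{slice}. Let $w=w_{k,h}$ be given by \eqref{w}. Suppose that \eqref{D} holds in $B_R\times I$ with $\lambda=k/R$. Then $E(t)=\fint w^2$ agrees a.e. with a locally absolutely continuous function on $I$, and for a.e. $t\in I$
\begin{equation}\label{energy}
\frac{k^2}2E'+\frac kR\fint\mathbf 1_{\{w>0\}}|\fa(Rx,t)|\le3^{1-p}\mu\Bigl(\Gamma\,\m(\{w>0\})-\fint|Dw|^p\Bigr),
\end{equation}
where $\Gamma=3^p\Lambda$.
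\end{proposition}

\begin{proof}
Let $\fb(z,t)=(\fa(Rx,t),-\fa(Ry,t))$, so that $v_t=R^{-1}\di_z\fb$. On $\{w>0\}$,
\begin{align}
Dw&=D\psi+\lambda^{-1}\bigl(Du(Rx,t),-Du(Ry,t)\bigr),\label{Dw}\\
\lambda\,\fb\cdot Dw&=(\fa\cdot Du)(Rx,t)+(\fa\cdot Du)(Ry,t)+\lambda\,\fb\cdot D\psi.\label{bDw}
\end{align}
In particular, $\fb\cdot Dw$ is integrable on $\BB\times I'$ for every $I'\Subset I$. We claim that
\begin{equation}\label{identity}
\frac{k^2}2E'=-\lambda\fint\fb\cdot Dw
\end{equation}
in the sense of distributions on $I$. This gives the absolute continuity of $E$.

Assume \eqref{identity} for the moment. Since $|D\psi|=1$, it follows from \eqref{bDw} and \eqref{D} that, on $\{w>0\}$,
\[
\lambda\,\fb\cdot Dw\ge\lambda|\fa(Rx,t)|+\mu\left(\frac{|Du(Rx,t)|^p+|Du(Ry,t)|^p}{\lambda^p}-2\Lambda\right).
\]
By \eqref{Dw}, the fraction is at least $3^{1-p}|Dw|^p-1$. Since $2\Lambda+1\le3\Lambda=3^{1-p}\Gamma$, we obtain \eqref{energy}.

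It remains to prove \eqref{identity}. For $\epsilon<\min\{1,R/2\}$, let $f_\epsilon$ denote the convolution of $f$, in $x$ only, with a standard nonnegative mollifier supported in $B_\epsilon$. We first show that
\begin{equation}\label{dominate}
|\fa_\epsilon|\,|Du_\epsilon|\le\gamma\,\bigl(|\fa|+\fa\cdot Du\bigr)_\epsilon\qquad\text{a.e. in }B_R\times I,
\end{equation}
with $\gamma$ independent of $\epsilon$.

Since $u$ is bounded, $|Du_\epsilon|\le M/\epsilon$ for some $M\ge1$ independent of $\epsilon$. By Lemma~\ref{L:structure}, there is $\Lambda_1\ge1$ such that \eqref{D} holds in each cylinder $B_\epsilon(x)\times I$, $x\in B_R$, with $\Lambda_1$ in place of $\Lambda$, with any $\lambda_1\in[1,M/\epsilon]$ in place of $\lambda$, and with a suitable $\mu_1$. Fix $t$ outside a null set and $x\in B_R$, and take
\[
\lambda_1=\Lambda_1^{-1/p}|Du_\epsilon(x,t)|\le M/\epsilon.
\]
If $\lambda_1<1$, then $|\fa_\epsilon||Du_\epsilon|\le\Lambda_1^{1/p}|\fa|_\epsilon$ at $(x,t)$. If $\lambda_1\ge1$, we average \eqref{D} against the mollifier. By Jensen's inequality, at $(x,t)$,
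\[
(\fa\cdot Du)_\epsilon\ge2\lambda_1|\fa_\epsilon|+\mu_1(t)\left(\frac{|Du_\epsilon|^p}{\lambda_1^p}-\Lambda_1\right)=2\Lambda_1^{-1/p}|\fa_\epsilon|\,|Du_\epsilon|.
\]
This proves \eqref{dominate}.

Define $v^\epsilon$, $\fb^\epsilon$ and $w^\epsilon$ as before, with $u_\epsilon$ and $\fa_\epsilon$ in place of $u$ and $\fa$. We have $\partial_tu_\epsilon=\di\fa_\epsilon\in L^1_{\rm loc}(I;L^\infty(B_R))$. Also $|v^\epsilon|\le\omega$ by \eqref{slice}, so $w^\epsilon(\cdot,t)$ is Lipschitz and vanishes on $\partial\BB$. The chain rule in $t$ and an integration by parts in $z$ give, for $\varphi\in C_c^\infty(I)$,
\begin{equation}\label{approx}
\frac{k^2}2\int_I\varphi'\fint(w^\epsilon)^2\,dt=\lambda\int_I\varphi\fint\fb^\epsilon\cdot Dw^\epsilon\,dt.
\end{equation}

Along a sequence $\epsilon\to0$, the functions $u_\epsilon$, $Du_\epsilon$ and $\fa_\epsilon$ converge almost everywhere. The gradient of $\psi-h-(\omega-v)/k$ vanishes a.e. on the zero set of this function, so $Dw^\epsilon\to Dw$ a.e. as well. By \eqref{dominate} and the analogue of \eqref{bDw},
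\[
|\fb^\epsilon\cdot Dw^\epsilon|\le\gamma\bigl(F_\epsilon(Rx,t)+F_\epsilon(Ry,t)\bigr),\qquad F=|\fa|+\fa\cdot Du.
\]
The right side converges in $L^1(\BB\times\operatorname{supp}\varphi)$. By Vitali's convergence theorem, we may pass to the limit in \eqref{approx}, and \eqref{identity} follows.
\end{proof}

\subsection{A Poincar\'e type inequality}
The next lemma plays the part of De Giorgi's isoperimetric inequality.

\begin{lemma}\label{L:poincare}
Let $w\in W^{1,p}(\BB)$ satisfy $0\le w\le\psi$, and suppose that $w$ vanishes on at least half of $\BB_r$ for every $r\in(0,1]$. Then, for every $\sigma\in(0,1)$,
\[
\fint w^2\le\sigma^2+\frac{\gamma_1}{\sigma^3}\Bigl(\fint w(\psi-w)\Bigr)^{1-1/p}\Bigl(1+\Bigl(\fint|Dw|^p\Bigr)^{1/p}\Bigr),
\]
where $\gamma_1$ depends only on $N$.
\end{lemma}

\begin{proof}
Outside $\BB_{1-\sigma}$ we have $w\le\sigma$. In $\BB_{1-\sigma}$, let $f=w/\psi\in[0,1]$ and $S=3f^2-2f^3$. There $S\ge f^2\ge w^2$ and $\psi\ge\sigma$, so
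\[
|DS|=6f(1-f)|Df|\le6\sigma^{-3}\,w(\psi-w)\,(1+|Dw|).
\]
Let $\bar S$ be the mean of $S$ over $\BB_{1-\sigma}$. Since $S$ vanishes on half of this ball, the $L^1$ Poincar\'e inequality gives
\[
\frac12\int_{\BB_{1-\sigma}}S=\frac12|\BB_{1-\sigma}|\,\bar S\le\int_{\BB_{1-\sigma}}|S-\bar S|\le\gamma(N)\int_{\BB_{1-\sigma}}|DS|.
\]
The result follows from H\"older's inequality, because $0\le w(\psi-w)\le1$.
\end{proof}

\subsection{Embedding}
Sobolev's inequality $\|f\|_{L^{n/(n-1)}}\le\gamma(n)\|Df\|_{L^1}$ for $f\in W_0^{1,1}(\BB)$, with $n=2N$, and H\"older's inequality give
\begin{equation}\label{sobolev}
\fint f\le\gamma_2\,\m(\{f>0\})^{1/n}\fint|Df|
\end{equation}
for every nonnegative $f\in W_0^{1,1}(\BB)$. The constant $\gamma_2$ depends only on $N$.

\subsection{Iteration}
Each step of the iterations in Section~\ref{S3} uses the following fact.

\begin{lemma}\label{L:ode}
Let $E$ be locally absolutely continuous on $(a,b)$, and let $Y$, $\delta$ and $\tau$ be positive. Suppose that $E\le Y+\delta$ on $(a,b)$, and that $E'\le-\delta/\tau$ a.e. on $\{E>Y\}$. Then $E\le Y$ on $(a+\tau,b)$.
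\end{lemma}

\begin{proof}
The function $(E-Y)_+$ is nonincreasing. If it is positive at some $t>a+\tau$, then it is positive on $(a,t]$. In that case $E(t)\le E(t-\tau)-\delta\le Y$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} Yu. A. Alkhutov and V. V. Zhikov, \emph{H\"older continuity of solutions of parabolic equations with variable nonlinearity exponent}, J. Math. Sci. (N.Y.) \textbf{179} (2011), 347--389.

\bibitem{An} C. A. Antonini, \emph{Schauder estimates for quasilinear parabolic equations with general Orlicz growth}, arXiv:2610.27426.

\bibitem{BGS} M. Bul\'i\v{c}ek, P. Gwiazda and J. Skrzeczkowski, \emph{Parabolic equations in Musielak--Orlicz spaces with discontinuous in time $N$-function}, arXiv:1911.10826.

\bibitem{CCV} L. Caffarelli, C. H. Chan and A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. \textbf{24} (2011), 849--869.

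\bibitem{CD88} Y. Z. Chen and E. DiBenedetto, \emph{On the local behavior of solutions of singular parabolic equations}, Arch. Rational Mech. Anal. \textbf{103} (1988), 319--345.

\bibitem{CD92} Y. Z. Chen and E. DiBenedetto, \emph{H\"older estimates of solutions of singular parabolic equations with measurable coefficients}, Arch. Rational Mech. Anal. \textbf{118} (1992), 257--271.

\bibitem{DG} E. De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. (3) \textbf{3} (1957), 25--43.

\bibitem{DB86} E. DiBenedetto, \emph{On the local behaviour of solutions of degenerate parabolic equations with measurable coefficients}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 487--535.

\bibitem{DB93} E. DiBenedetto, \emph{Degenerate parabolic equations}, Springer, New York, 1993.

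\bibitem{DGV} E. DiBenedetto, U. Gianazza and V. Vespri, \emph{Harnack's inequality for degenerate and singular parabolic equations}, Springer, New York, 2012.

\bibitem{GSV} U. Gianazza, M. Surnachev and V. Vespri, \emph{A new proof of the H\"older continuity of solutions to $p$-Laplace type parabolic equations}, Adv. Calc. Var. \textbf{3} (2010), 263--278.

\bibitem{HO} P. H\"ast\"o and J. Ok, \emph{Higher integrability for parabolic systems with Orlicz growth}, arXiv:1905.05577.

\bibitem{HL} S. Hwang and G. M. Lieberman, \emph{H\"older continuity of a bounded weak solution of generalized parabolic $p$-Laplacian equations}, arXiv:1407.0531.

\bibitem{HL1} S. Hwang and G. M. Lieberman, \emph{H\"older continuity of bounded weak solutions to generalized parabolic $p$-Laplacian equations I: degenerate case}, Electron. J. Differential Equations \textbf{2015}, No. 287, 1--32.

\bibitem{HL2} S. Hwang and G. M. Lieberman, \emph{H\"older continuity of bounded weak solutions to generalized parabolic $p$-Laplacian equations II: singular case}, Electron. J. Differential Equations \textbf{2015}, No. 288, 1--24.

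\bibitem{KMS} W. Kim, K. Moring and L. S\"arki\"o, \emph{H\"older regularity for degenerate parabolic double-phase equations}, J. Differential Equations \textbf{434} (2025), 113231.

\bibitem{Kr67} S. N. Kruzhkov, \emph{Nonlinear parabolic equations with two independent variables}, Trudy Moskov. Mat. Obshch. \textbf{16} (1967), 329--346.

\bibitem{Kr69} S. N. Kruzhkov, \emph{Results concerning the nature of the continuity of solutions of parabolic equations and some of their applications}, Mat. Zametki \textbf{6} (1969), 97--108.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Transl. Math. Monogr. 23, Amer. Math. Soc., Providence, RI, 1968.

\bibitem{Liao} N. Liao, \emph{A unified approach to the H\"older regularity of solutions to degenerate and singular parabolic equations}, J. Differential Equations \textbf{268} (2020), 5704--5750.

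\bibitem{Lie91} G. M. Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. Partial Differential Equations \textbf{16} (1991), 311--361.

\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem{OSS} J. Ok, G. Scilla and B. Stroffolini, \emph{Regularity theory for parabolic systems with Uhlenbeck structure}, J. Math. Pures Appl. \textbf{182} (2024), 116--163.

\bibitem{SS} A. Sen and J. Siltakoski, \emph{Higher integrability for parabolic double phase equations with an improved gap bound}, arXiv:2606.10590.

\bibitem{SV1} I. I. Skrypnik and M. V. Voitovych, \emph{$\mathcal B_1$ classes of De Giorgi--Ladyzhenskaya--Ural'tseva and their applications to elliptic and parabolic equations with generalized Orlicz growth conditions}, arXiv:2006.05764.

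\bibitem{SV2} I. I. Skrypnik and M. V. Voitovych, \emph{On the continuity of solutions of quasilinear parabolic equations with generalized Orlicz growth under non-logarithmic conditions}, arXiv:2102.01550.

\end{thebibliography}

\end{document}
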